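\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PD}{PD}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
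\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{The Burnside problem for $\Ham(\Ss^2\times N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed aspherical symplectic manifold of any dimension. We prove that every periodic group of Hamiltonian diffeomorphisms of $\Ss^2\times N$ is isomorphic to a subgroup of $\SO(3)$. In particular, it is finite whenever it is finitely generated. No bound on the exponent is assumed. The same holds for every symplectic form on a sphere bundle over a closed orientable surface of positive genus.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A group is \emph{periodic} when each of its elements has finite order, and it has \emph{bounded exponent} when these orders are bounded. Burnside \cite{Bu} asked whether a finitely generated periodic group has to be finite. Schur \cite{Sc} proved that this is so for subgroups of $\GL_n(\C)$. For abstract groups it is false, by work of Golod \cite{Go}, and it remains false in bounded exponent, by work of Novikov and Adian \cite{NA}.

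One of the tests for the analogy between linear groups and transformation groups is the following question of Ghys and Farb (see \cite{Fi}).

\begin{question}\label{q:burnside}
Is every finitely generated periodic group of homeomorphisms, or of diffeomorphisms, of a closed connected manifold finite?
\end{question}

Guelman and Liousse \cite{GL1,GL2} answered it for hyperbolic surfaces and for measure preserving groups on $\T^2$. Conejeros \cite{Co} treated $2$-groups of bounded exponent on $\Ss^2$, and Rebelo and Silva \cite{RS} treated the symplectomorphism groups of a class of $4$-manifolds. On a symplectically aspherical manifold there are no non-trivial Hamiltonian diffeomorphisms of finite order at all, by Polterovich \cite{Po2}. Atallah and Shelukhin \cite{AS} extended this to Calabi--Yau and negative monotone manifolds.

The question is harder when a non-abelian compact connected Lie group acts on the manifold, because a positive answer then contains Schur's theorem for that group. The basic result of this kind is due to Hurtado, Kocsard and Rodr\'iguez-Hertz \cite{HKR}: a finitely generated group of bounded exponent of smooth area preserving diffeomorphisms of $\Ss^2$ is finite. Their proof relies on uniformization and on quasiconformal maps of the sphere. In higher dimensions they deal with hyperbolic manifolds and with measure preserving groups on tori, where no such Lie group acts.

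We extend their theorem on $\Ss^2$ to a family of manifolds of every even dimension, with no assumption on the exponent. All diffeomorphisms below are $C^\infty$, and \emph{aspherical} means connected with contractible universal cover.

\begin{theorem}\label{thm:product}
Let $N$ be a closed aspherical symplectic manifold, and give $\Ss^2\times N$ a product symplectic form. Then every finitely generated periodic subgroup of $\Ham(\Ss^2\times N)$ is finite.
\end{theorem}

For example, $N$ can be a torus $\T^{2k}$, a product of surfaces of positive genus, or a compact ball quotient. When $N$ is a point, the statement contains the theorem of \cite{HKR}. We will actually determine all periodic subgroups, on a larger class of manifolds.

\begin{definition}\label{def:ruled}
A closed symplectic manifold $(M,\omega)$ is \emph{aspherically ruled} if there is a smooth $\Ss^2$-bundle $\pi\colon M\to N$ over a closed aspherical symplectic manifold such that:
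\begin{enumerate}
\item $\pi$ is holomorphic for some tame almost complex structures on $M$ and $N$;
\item the Euler class $e$ of the vertical tangent bundle satisfies $e^2=0$ in $H^4(M;\Q)$.
\end{enumerate}
\end{definition}

The products in Theorem~\ref{thm:product} are aspherically ruled. So is every $\Ss^2$-bundle over a closed orientable surface of positive genus, with any symplectic form. Here (1) follows from the classification of Lalonde and McDuff \cite{LM}, and (2) holds because $e^2$ is pulled back from the base.

\begin{theorem}\label{thm:main}
Let $M$ be aspherically ruled. Then every periodic subgroup of $\Ham(M)$ is locally finite and is isomorphic to a subgroup of $\SO(3)$.
\end{theorem}

Since $\SO(3)$ acts on $\Ss^2\times N$, this gives the exact list of periodic subgroups of $\Ham(\Ss^2\times N)$. For finite subgroups it is a sharp form, on these manifolds, of the Jordan property of $\Ham$ proved by Mundet i Riera \cite{Mu}. The Hamiltonian hypothesis is needed for the classification, since $\Diff(\Ss^2\times\T^2)$ is not even Jordan \cite{CPS}. Finiteness passes to the identity component of the symplectomorphism group:

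\begin{corollary}\label{cor:symp}
If $M$ is aspherically ruled, then every finitely generated periodic subgroup of $\Symp_0(M)$ is finite.
\end{corollary}

These results do not settle Question~\ref{q:burnside} in general. Our argument needs each periodic map to be described by a single angle, so it does not cover $\C P^2$ or $\Ss^2\times\Ss^2$. It also uses the symplectic form in an essential way.

\subsection{Outline of the paper}

In \S\ref{sec:prelim} we collect what we need from Floer theory and from group theory.

Let $G<\Ham(M)$ be periodic. In \S\ref{sec:angle} we attach a rotation angle to each element of a double cover of $G$. We prove that these angles obey the same triangle inequality as the angles of matrices in $\SU(2)$. The idea that Floer theory produces such eigenvalue inequalities is due to Entov \cite{En}. Here the maps are not assumed to lie in a common compact group, to belong to circle actions, or to preserve the ruling. We locate their fixed points by Smith theory on the universal cover, and we use spectral invariants which only see the fiber. The combination of Smith theory and Morse--Bott Floer theory for a single periodic map follows \cite{AS}.

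The rest of the proof is group theory, and it is based on one observation. Along a coset of a cyclic group generated by an element of small angle, the angle moves in small steps, and it has to cross the angle of an involution. In \S\ref{sec:bounded} we assume bounded exponent. Unless $G$ is cyclic, the crossing then produces an actual involution, and a theorem of Shunkov shows that $G$ is locally finite. In \S\ref{sec:unbounded} we assume unbounded exponent and rescale the angle to get a Banach space on which $G$ acts. The crossing shows that a subgroup of finite index acts by finite rank perturbations of the identity, so Schur's theorem applies. The proofs are completed in \S\ref{sec:end}.

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $M$ is aspherically ruled, of dimension $2n$. Homology has rational coefficients unless we say otherwise, and $b(\cdot)$ is the total Betti number.

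\subsection{Quantum homology of $M$}

The universal cover $\widehat M$ is homotopy equivalent to $\Ss^2$, and its deck group is $\Pi=\pi_1(N)$. The group $\pi_2(M)\cong\Z$ is generated by the class $F$ of a fiber, and $c_1(F)=2$. We scale $\omega$ so that $\omega(F)=1$. In particular $M$ is monotone. By the Leray--Hirsch theorem, $H^*(M)$ is a free $H^*(N)$-module with basis $1,e$, so $b(M)=2b(N)$. Let $u\in H^{2n-2}(M)$ be the pull-back of the orientation class of $N$. It is Poincar\'e dual to $F$.

We use the quantum homology $QH_*=H_*(M)\otimes\Q[q,q^{-1}]$, where $\deg q=4$. Its product $*$ has degree $-2n$ and unit $[M]$ (see \cite{MS}). Put
\[
F_{2k}=q^kF,\qquad F_{2k-1}=q^k[\pt],
\]
so that $F_j$ has degree $2j+2$.

\begin{lemma}\label{lem:qh}
For each $\alpha\in QH_{2n+2j}$ there is $\lambda(\alpha)\in\Q$ such that $\alpha*F_i=\lambda(\alpha)F_{i+j}$ for all $i\in\Z$. Consequently $\lambda(\alpha*\beta)=\lambda(\alpha)\lambda(\beta)$. Moreover, for every compatible almost complex structure, each point of $M$ lies on a holomorphic sphere of class $F$.
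\end{lemma}

\begin{proof}
Use the almost complex structures of Definition~\ref{def:ruled}. Holomorphic spheres in $N$ are constant, so every holomorphic sphere in $M$ lies in a fiber. The fibers have holomorphically trivial normal bundle and are therefore regular. Hence the Gromov--Witten count of spheres of class $F$ through a point is $1$. Since $F$ has minimal positive area, the last assertion follows from Gromov compactness.

Let $\kappa$ be $F$ or $[\pt]$, and suppose that $GW_{kF}(\kappa,\beta,\gamma)\neq0$ with $k\geq1$. Then $\deg\kappa+\deg\beta+\deg\gamma=4n-4k$. A cycle of dimension less than $2n-2$ can be moved off a given fiber, so $\deg\beta,\deg\gamma\geq2n-2$. It follows that $k=1$, $\kappa=[\pt]$ and $\beta,\gamma\in H_{2n-2}(M)$. In this case the invariant is $(\beta\cdot F)(\gamma\cdot F)$, by the divisor axiom. Thus
\[
\beta*F=(\beta\cdot F)[\pt],\qquad \beta*[\pt]=(\beta\cdot F)q^{-1}F\qquad\text{for }\beta\in H_{2n-2}(M),
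\]
while homology classes of smaller degree annihilate $F$ and $[\pt]$. This gives $\lambda$, and it is multiplicative because $*$ is associative.
\end{proof}

\subsection{Action and mean index}

We write $\tilde g$ for an element of the universal cover $\widetilde{\Ham}(M)$ lying over $g\in\Ham(M)$. Hamiltonians are normalized to have mean zero. Orbits of Hamiltonian loops are contractible, so lifting isotopies defines an action $g\mapsto\hat g$ of $\Ham(M)$ on $\widehat M$ which commutes with $\Pi$. The set
\[
Z(g)=\Fix(\hat g)/\Pi\subset M
\]
consists of the fixed points whose orbit is contractible. It is non-empty, by Floer theory.

A point of $Z(g)$, together with a disk capping its orbit, has an action $\mathcal A$ and a mean index $\Delta$. We follow the conventions of \cite{GG}, in which a small maximum has positive mean index. The number
\[
x=\Delta/2
\]
will be called the \emph{winding} of the capped orbit. Let $\Spec(\tilde g)$ and $W(\tilde g)$ be the sets of all actions and of all windings. We use the following standard properties.
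\begin{itemize}
\item Changing the capping adds an arbitrary integer multiple of $(1,2)$ to $(\mathcal A,x)$.
\item Passing from $\tilde g$ to $\tilde g^k$ multiplies $(\mathcal A,x)$ by $k$, for every $k\in\Z$.
\item The set $W(\tilde g)$ depends only on the conjugacy class of $\tilde g$.
\item If $\ell\in\pi_1\Ham(M)$, then $W(\ell)$ is a coset of $2\Z$ in $\Z$, and $W(\ell\tilde g)=W(\ell)+W(\tilde g)$.
\end{itemize}

The next lemma is a form of Polterovich's action--Maslov invariant \cite{Po1}.

\begin{lemma}\label{lem:mu}
If $g$ has finite order, there is $\mu(\tilde g)\in\R$ such that $\mathcal A=\mu(\tilde g)+x/2$ for every capped orbit of $\tilde g$. Moreover $\mu(\tilde g^k)=k\mu(\tilde g)$ for all $k\in\Z$.
\end{lemma}

\begin{proof}
The number $\mathcal A-x/2$ does not depend on the capping. For a loop every point is fixed, and both $\mathcal A$ and $x$ are constant along continuous families of capped orbits. As $M$ is connected, $\mathcal A-x/2$ is constant. The general case follows by passing to a power of $\tilde g$ which is a loop.
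\end{proof}

\subsection{Spectral invariants}

The Floer homology of $\tilde g$ is isomorphic to $QH_*$, and the cap action of $u$ corresponds to multiplication by $F$. The action filtration assigns a level $c(\alpha,\tilde g)$ to each non-zero $\alpha\in QH_*$. These \emph{spectral invariants} have the following properties \cite{Sw,Oh,MS}. The number $c(\alpha,\tilde g)$ belongs to the closed set $\Spec(\tilde g)$. It is $1$-Lipschitz for the uniform norm on Hamiltonians. For $\alpha=\sum_kq^k\beta_k$ one has $c(\alpha,\id)=\max\{k:\beta_k\neq0\}$. Finally,
\[
c(\alpha*\beta,\tilde g\tilde h)\leq c(\alpha,\tilde g)+c(\beta,\tilde h)\qquad\text{if }\alpha*\beta\neq0.
\]

For $j\in\Z$ we define
\[
\tau_j(\tilde g)=\inf\{c(\alpha,\tilde g):\alpha\in QH_{2n+2j},\ \lambda(\alpha)\neq0\}.
\]
This is a finite number which lies in $\Spec(\tilde g)$ and depends continuously on the Hamiltonian. By Lemma~\ref{lem:qh},
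\begin{equation}\label{eq:tau}
\tau_{i+j}(\tilde g\tilde h)\leq\tau_i(\tilde g)+\tau_j(\tilde h).
\end{equation}

\subsection{Local Floer homology}

Let $g$ have finite order. Since finite groups can be linearized at a fixed point, the components of $Z(g)$ are closed symplectic submanifolds, and they are Morse--Bott. The Floer homology in a narrow action window is the direct sum of the local Floer homologies of the capped components in that window. This splitting respects the cap action, because trajectories of small energy stay near one component.

\begin{proposition}[Po\'zniak, Atallah--Shelukhin]\label{prop:local}
Let $g$ have finite order and let $P$ be a component of $Z(g)$ of codimension two, capped so that its winding is $x$. Then $x\notin\Z$, and the local Floer homology of $P$ is $H_{*-2\lceil x\rceil}(P)$. The class $u$ acts on it by the usual cap product with $u|_P$.
\end{proposition}

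Po\'zniak \cite[Theorem 3.4.11]{Pz} obtains the isomorphism by identifying the Floer trajectories near $P$, for a suitable perturbation, with the gradient lines of a Morse function on $P$. The cap action is defined by evaluating the same trajectories in a tubular neighborhood of $P$, so it becomes the Morse-theoretic cap product. For maps of finite order no orientation local system appears, and the isomorphism holds over any coefficient ring \cite[\S1.2]{AS}. To read off the degree, note that $g$ rotates the normal bundle by the angle $2\pi x$, up to sign. For $0<x<1$ the component has the index of a Morse--Bott maximum, so its top degree is $2n$. Each further full turn adds $2$.

\subsection{Three theorems on groups}

Besides Schur's theorem, quoted in \S\ref{sec:intro}, we need the following two results.

\begin{theorem}[Shunkov \cite{Sh}]\label{thm:shunkov}
A periodic group which contains an involution with finite centralizer is locally finite.
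\end{theorem}

\begin{theorem}[Polymath \cite{Pm}]\label{thm:polymath}
Let $\mathcal V$ be a group and let $|\cdot|\colon\mathcal V\to[0,\infty)$ satisfy $|vw|\leq|v|+|w|$ and $|v^k|=|k|\,|v|$ for all $v,w\in\mathcal V$ and $k\in\Z$. Then there is a homomorphism $\phi$ from $\mathcal V$ to a real Banach space such that $|v|=\|\phi(v)\|$ for all $v$.
\end{theorem}

\section{The rotation angle}\label{sec:angle}

A matrix in $\SU(2)$ has eigenvalues $e^{\pm i\pi\theta}$ for a unique $\theta\in[0,1]$. The next definition lists the properties of $\theta$ that we are going to use.

\begin{definition}\label{def:angle}
An \emph{angle structure} on a periodic group $G$ consists of a central extension $1\to\{1,z\}\to\Gamma\to G\to1$ and a conjugation invariant function $\theta\colon\Gamma\to[0,1]$ such that, for all $a,b\in\Gamma$:
\begin{enumerate}
\item[(A1)] $\theta(a)=0$ if and only if $a=1$, and $\theta(za)=1-\theta(a)$;
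\item[(A2)] $\theta(a^k)=\dist(k\theta(a),2\Z)$ for every $k\in\Z$;
\item[(A3)] $\theta(ab)\leq\theta(a)+\theta(b)$;
\item[(A4)] if equality holds in (A3), the images of $a$ and $b$ generate a cyclic subgroup of $G$.
\end{enumerate}
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:angle}
Every periodic subgroup of $\Ham(M)$ has an angle structure.
\end{theorem}

The main step is the computation of the numbers $\tau_j$.

\begin{proposition}\label{prop:spectrum}
Let $g\neq\id$ have finite order. Then $W(\tilde g)=\{\pm\vartheta\}+2\Z$ for some $\vartheta\in(0,1)$. If $x_j(\tilde g)$ denotes the unique element of $W(\tilde g)$ in $(j,j+1)$, then
\begin{equation}\label{eq:spectrum}
\tau_j(\tilde g)=\mu(\tilde g)+\tfrac12x_j(\tilde g)\qquad\text{for all }j\in\Z.
\end{equation}
\end{proposition}

We first prove it for maps of prime power order, where Smith theory describes the fixed set. The general case will then be deduced from \eqref{eq:tau}.

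\subsection{Elements of prime power order}

\begin{lemma}\label{lem:smith}
Suppose that the order of $g\neq\id$ is a power of the prime $p$. Then $\Fix(\hat g)$ has exactly two components $X_+$ and $X_-$, both of codimension two. Let $\Pi'<\Pi$ be the subgroup of index at most two which preserves each of them, and let $N'$ be the corresponding cover of $N$. Then the projections $X_\pm/\Pi'\to N'$ induce isomorphisms in rational homology.
\end{lemma}

\begin{proof}
By Smith theory \cite[Chapter III, \S7]{Br}, the non-empty set $X=\Fix(\hat g)$ has the $\Fp$-cohomology of a sphere $\Ss^r$, with $0\leq r\leq2$. Choose a finite index subgroup $\Pi''<\Pi$ which acts trivially on $H^*(X;\Fp)$. It is the fundamental group of a closed oriented aspherical manifold of dimension $2n-2$. The spectral sequence of the covering $X\to X/\Pi''$ therefore gives
\[
H^{2n-2+r}(X/\Pi'';\Fp)\neq0.
\]
The components of $X$ are proper symplectic submanifolds, so their dimension is at most $2n-2$. Hence $r=0$, and $X$ has two components, each of them $\Fp$-acyclic.

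It follows that the maps $X_\pm/\Pi'\to N'$ induce isomorphisms in $\Fp$-homology. They are maps between closed manifolds, so their mapping cones have finitely generated homology and are also rationally acyclic. In particular $\dim X_\pm=2n-2$.
\end{proof}

\begin{lemma}\label{lem:primepower}
Suppose that $g\neq\id$ has prime power order. Then $Z(g)$ has exactly two components $P_+$ and $P_-$. They have codimension two and satisfy $P_\pm\cdot F>0$. Moreover, Proposition~\ref{prop:spectrum} holds for $g$.
\end{lemma}

\begin{proof}
\emph{Step 1: the Floer filtration.} Assume for the moment that $\Pi'=\Pi$, and put $P_\pm=X_\pm/\Pi$. By Lemma~\ref{lem:smith} we have $b(P_\pm)=b(N)$ and $P_\pm\cdot F=\langle u,[P_\pm]\rangle\neq0$.

In each degree, the dimension of $QH_*$ is at most the sum of the dimensions of the local Floer homologies. Add these inequalities over four consecutive degrees. By Proposition~\ref{prop:local} the two sides become $b(M)$ and $b(P_+)+b(P_-)$, and both equal $2b(N)$. So there is no cancellation: the graded space associated with the action filtration of $QH_*$ is the direct sum of the local Floer homologies.

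Consider a capped component with winding in $(j,j+1)$. Its fundamental class has degree $2n+2j$, and $u$ sends this class to a non-zero multiple of its point class. The rank of a filtered map is at least the rank of the associated graded map. By Lemma~\ref{lem:qh}, multiplication by $F$ has rank at most one on $QH_{2n+2j}$. So at most one capped component has winding in $(j,j+1)$. The windings of each of $P_+$ and $P_-$ form a coset of $2\Z$ in $\R\setminus\Z$. We conclude that
\begin{equation}\label{eq:one}
\text{for each $j\in\Z$, exactly one capped component has winding in $(j,j+1)$.}
\end{equation}

Call this winding $x_j$. By Lemma~\ref{lem:mu}, the capped components are ordered in the same way by action and by winding. Those with winding less than $x_j$ have no local homology in degree $2n+2j$. Hence $c(\alpha,\tilde g)\geq\mu(\tilde g)+x_j/2$ for every non-zero $\alpha\in QH_{2n+2j}$. Equality holds for a class $\alpha$ whose leading term is the fundamental class of the component with winding $x_j$. For this class $\alpha*F$ has a non-zero leading term, so $\lambda(\alpha)\neq0$. This proves \eqref{eq:spectrum}.

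\emph{Step 2: $\Pi'=\Pi$.} Otherwise $\widehat M/\Pi'$ is an aspherically ruled double cover of $M$, and Step 1 applies to the lift of $\tilde g$. The deck involution commutes with the lifted isotopy and exchanges the two components. So they have the same windings, which contradicts \eqref{eq:one}.

\emph{Step 3: positivity.} Choose a compatible almost complex structure invariant under $g$. Then $P_\pm$ are almost complex hypersurfaces. By Lemma~\ref{lem:qh} there is a holomorphic sphere of class $F$ through a point outside $Z(g)$. Positivity of intersections \cite[Proposition 7.1]{CM} gives $P_\pm\cdot F\geq0$, and we already know that these numbers are not zero.

\emph{Step 4: the two windings are opposite.} Let $m$ be the order of $g$. Let $x$ be a winding of $P_+$ and let $-y$ be a winding of $P_-$. If $m\mid k$, then $kx$ and $ky$ are integers. If $m\nmid k$, then $Z(g^k)$ contains $Z(g)$ and also consists of two connected submanifolds of codimension two, so $Z(g^k)=Z(g)$. Applying \eqref{eq:one} to $\tilde g^k$, we find that $\sin(\pi kx)$ and $\sin(\pi ky)$ have the same sign for every $k\in\Z$.

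The least period of this sequence of signs is the order of $x$ in $\R/2\Z$, and it is also the order of $y$. Call it $r$, and note that $r\geq3$. We claim that $x\equiv y$ modulo $2$. After multiplying both by an integer prime to $r$, we may assume that $x\equiv2/r$. Then, for $0\leq k<r$, the class of $ky$ lies in $(0,1)$ exactly when $0<k<r/2$. So $k_0y\equiv2/r$ for some $0<k_0<r/2$. If $k_0>1$, both $y$ and $(k_0-1)y$ have representatives in $[2/r,1)$, and their sum cannot be congruent to $2/r$. Hence $k_0=1$. This proves the claim, and so $W(\tilde g)=\{\pm x\}+2\Z$.
\end{proof}

\subsection{Elements of arbitrary finite order}

The next lemma is the only place where the hypothesis $e^2=0$ is used.

\begin{lemma}\label{lem:share}
Let $g$ have finite order and let $h,h'\neq\id$ be powers of $g$ whose orders are prime powers. Then $Z(h)$ and $Z(h')$ have a common component.
\end{lemma}

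\begin{proof}
Let $P_\pm$ and $P'_\pm$ be their components. The sets $Z(h)$ and $Z(h')$ meet, since both contain $Z(g)$. This settles the case $n=1$, so let $n\geq2$. Put $d_\pm=P_\pm\cdot F$ and $d'_\pm=P'_\pm\cdot F$. We can write
\[
\PD(P_\pm)/d_\pm=e/2+\pi^*\eta_\pm,\qquad\eta_\pm\in H^2(N).
\]
The product of these two classes is zero, because $P_+$ and $P_-$ are disjoint. Its coefficient on $e$ is $(\eta_++\eta_-)/2$, so $\eta_++\eta_-=0$. Therefore $\PD(P_+)/d_++\PD(P_-)/d_-=e$, and the same holds for $h'$.

Suppose that there is no common component. Choose a compatible almost complex structure invariant under $g$. By linearizing the group $\langle h,h'\rangle$ at a common fixed point, we see that two components which are tangent somewhere must coincide. So the four intersections $P_s\cap P'_t$ are transverse, and they are almost complex submanifolds. At least one of them is non-empty. Hence
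\[
0=\int_Me^2\omega^{n-2}=\sum_{s,t\in\{+,-\}}\frac1{d_sd'_t}\int_{P_s\cap P'_t}\omega^{n-2}>0,
\]
which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
Choose integers $k_i$ with $\sum_ik_i=1$ such that each $h_i=g^{k_i}$ is non-trivial and has prime power order. The two components of $Z(h_i)$ divide $Z(g)$ into at most two parts. By Lemma~\ref{lem:share}, this partition does not depend on $i$.

Let $x$ and $x'$ be windings of $\tilde g$ at two points of $Z(g)$. If the points are in the same part, then $k_ix\equiv k_ix'$ modulo $2$ for all $i$. If they are not, then $k_ix\equiv-k_ix'$ for all $i$, by Lemma~\ref{lem:primepower}. Adding over $i$ gives $x'\equiv\pm x$. Also $x\notin\Z$, since $k_1x\notin\Z$. Thus
\begin{equation}\label{eq:incl}
W(\tilde g)\subset\{\pm\vartheta\}+2\Z\qquad\text{for some }\vartheta\in(0,1).
\end{equation}

Put $\sigma_j=2\tau_j-2\mu$. By Lemma~\ref{lem:mu} we have $\sigma_j(\tilde g)\in W(\tilde g)$. In view of \eqref{eq:incl}, the whole proposition will follow once we show that $j\leq\sigma_j(\tilde g)\leq j+1$ for all $j$.

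We use induction on the number of primes dividing the order of $g$. The first case is Lemma~\ref{lem:primepower}. In general, write $\tilde g=\tilde a\tilde b$, where $\tilde a$ and $\tilde b$ are powers of $\tilde g$ and $a,b$ have coprime orders greater than one. The function $\mu$ is additive on powers of $\tilde g$, so \eqref{eq:tau} holds there with $\sigma$ in place of $\tau$. By induction, $\sigma_{i-1}+\sigma_i=2i$ at each of $\tilde a$, $\tilde a^{-1}$ and $\tilde b$. Therefore
\begin{align*}
2\sigma_j(\tilde g)&\leq\sigma_0(\tilde a)+\sigma_j(\tilde b)+\sigma_{-1}(\tilde a)+\sigma_{j+1}(\tilde b)=2j+2,\\
2j=\sigma_j(\tilde b)+\sigma_{j-1}(\tilde b)&\leq\sigma_0(\tilde a^{-1})+\sigma_{-1}(\tilde a^{-1})+2\sigma_j(\tilde g)=2\sigma_j(\tilde g).\qedhere
\end{align*}
\end{proof}

\subsection{The triangle inequality}

\begin{lemma}\label{lem:triangle}
Suppose that $g$, $h$ and $gh$ are non-trivial and have finite order. Then
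\[
x_{i+j}(\tilde g\tilde h)\leq x_i(\tilde g)+x_j(\tilde h)\qquad\text{for all }i,j\in\Z.
\]
If $Z(g)$ and $Z(gh)$ are disjoint, the inequality is strict.
\end{lemma}

\begin{proof}
Put $\delta=2\mu(\tilde g)+2\mu(\tilde h)-2\mu(\tilde g\tilde h)$. By \eqref{eq:tau} and \eqref{eq:spectrum},
\begin{equation}\label{eq:delta}
x_{i+j}(\tilde g\tilde h)\leq x_i(\tilde g)+x_j(\tilde h)+\delta.
\end{equation}
Inversion changes the sign of $\mu$. It preserves each $x_j$, because the sets $W$ are symmetric. So the product $\tilde h^{-1}\tilde g^{-1}$ gives \eqref{eq:delta} with $-\delta$ in place of $\delta$. The average of the two is the desired inequality.

Now suppose that $Z(g)\cap Z(gh)=\emptyset$. It is enough to show that \eqref{eq:delta} is strict. Choose a function $K$ of mean zero which equals $-1$ near $Z(g)$ and $0$ near $Z(gh)$, and let $\tilde\varphi^s$ be its flow. This flow is the identity near both sets. For small $s>0$, compactness gives $Z(\varphi^sg)=Z(g)$ and $Z(\varphi^sgh)=Z(gh)$, and hence
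\[
\Spec(\tilde\varphi^s\tilde g)=\Spec(\tilde g)-s,\qquad\Spec(\tilde\varphi^s\tilde g\tilde h)=\Spec(\tilde g\tilde h).
\]
These sets are discrete and the numbers $\tau_j$ vary continuously with $s$. Therefore
\[
\tau_{i+j}(\tilde g\tilde h)=\tau_{i+j}(\tilde\varphi^s\tilde g\tilde h)\leq\tau_i(\tilde\varphi^s\tilde g)+\tau_j(\tilde h)=\tau_i(\tilde g)+\tau_j(\tilde h)-s.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fixed}
A finitely generated periodic subgroup of $\Ham(M)$ which fixes a point of $\widehat M$ is cyclic.
\end{lemma}

\begin{proof}
A diffeomorphism of finite order with trivial derivative at a fixed point is the identity. So the derivative at the fixed point is a faithful representation, and the group is finite by Schur's theorem. We may thus regard it as a subgroup of $\mathrm U(n)$. By Lemma~\ref{lem:smith}, each element of prime order fixes a complex hyperplane, so its determinant is not $1$. Hence the determinant is injective on the group.
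\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
Let $\widetilde G$ be the preimage of $G$ in $\widetilde{\Ham}(M)$. The pairs $(\ell,k)$ with $k\in W(\ell)$ form a subgroup of index two in $\pi_1\Ham(M)\times\Z$, and it is central in $\widetilde G\times\Z$. Let $\Gamma$ be the quotient of $\widetilde G\times\Z$ by this subgroup, and let $z$ be the class of $(\id,1)$. Define
\[
\theta(\tilde g,k)=\dist(x+k,2\Z),\qquad x\in W(\tilde g).
\]
By Proposition~\ref{prop:spectrum} this does not depend on $x$. It descends to a conjugation invariant function on $\Gamma$. Properties (A1) and (A2) hold because windings are multiplied by $k$ under $k$-th powers and are integers only when $g=\id$.

Let $a=(\tilde g,k)$ and $b=(\tilde h,l)$. If one of $g$, $h$, $gh$ is trivial, then (A3) follows from (A1) and (A2), and $\langle g,h\rangle$ is cyclic. Otherwise we have
\[
\theta(a)=x_{-k}(\tilde g)+k,\qquad\theta(b)=x_{-l}(\tilde h)+l,\qquad\theta(ab)=x_{-k-l}(\tilde g\tilde h)+k+l,
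\]
so (A3) is Lemma~\ref{lem:triangle}. If equality holds, then $Z(g)$ meets $Z(gh)$. So $\hat g$ and $\hat h$ have a common fixed point, and Lemma~\ref{lem:fixed} gives (A4).
\end{proof}

\section{The bounded exponent case}\label{sec:bounded}

From now on $G$ is an abstract periodic group with an angle structure $(\Gamma,\theta)$. Every subgroup of $G$ inherits an angle structure. In this section we prove:

\begin{theorem}\label{thm:bounded}
If $G$ is finitely generated and has bounded exponent, then $G$ is isomorphic to a finite subgroup of $\SO(3)$.
\end{theorem}

We begin with some remarks which hold for any exponent. By (A2) and (A3), the formula $\theta(ab^{-1})$ defines a bi-invariant metric on $\Gamma$, and $|\theta(ab)-\theta(b)|\leq\theta(a)$. By (A1) and (A2), $z$ is the only involution of $\Gamma$. Hence the preimage $C$ of a cyclic subgroup of order $m$ of $G$ is cyclic of order $2m$. If $b$ generates $C$, then (A2) shows that $\theta(b)$ has order $2m$ in $\R/2\Z$. So $C$ has a generator $a$ such that
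\[
a^m=z,\qquad\theta(a^j)=j/m\quad\text{for }0\leq j\leq m.
\]
This generator is unique up to inversion. We call $a^{\pm1}$ the \emph{short generators} of $C$.

If $a$ is a short generator and $\gamma\in\Gamma$, then
\begin{equation}\label{eq:cross}
\begin{gathered}
\text{the sequence }\theta(\gamma),\theta(a\gamma),\dots,\theta(a^m\gamma)\text{ goes from }\theta(\gamma)\text{ to }1-\theta(\gamma)\\
\text{in steps of size at most }1/m.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:odd}
If $G$ has bounded exponent and contains no involution, then $G$ is cyclic.
\end{lemma}

\begin{proof}
Let $m$ be the largest order of an element of $G$, and let $a$ be a short generator of order $2m$. The angle of any element of $\Gamma$ is a fraction with odd denominator at most $m$, so it differs from $1/2$ by at least $1/(2m)$.

Take $\gamma\in\Gamma$. After multiplying by $z$ if necessary, we have $\theta(\gamma)<1/2$. By \eqref{eq:cross} there is $y=a^j\gamma$ with $\theta(y)<1/2<\theta(ay)$. Then
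\[
\theta(ay)-\theta(y)\geq1/m=\theta(a).
\]
By (A3) and (A4), the images of $a$ and $y$ generate a cyclic group. Since $m$ is maximal, $y\in\langle a\rangle$. Hence $\gamma\in\langle a\rangle$.
\end{proof}

It follows that every finite abelian subgroup of $\Gamma$ is cyclic. Indeed, its $2$-part has at most one involution, and its odd part embeds in $G$.

\begin{lemma}\label{lem:centralizer}
If $G$ has bounded exponent, then the centralizer in $\Gamma$ of any $c\notin\{1,z\}$ is a finite cyclic group.
\end{lemma}

\begin{proof}
We may replace $c$ by a short generator of $\langle c,z\rangle$. Then $z\in\langle c\rangle$ and $\theta(c)\leq1/2$. Choose a cyclic subgroup of largest order containing $c$. One of its short generators $a$ satisfies $c=a^r$ and $\theta(c)=r\theta(a)$, for some $r\geq1$.

Let $\gamma$ commute with $c$. The group $\langle\gamma,c\rangle$ is cyclic, so it has a short generator $b$ with $c=b^l$ and $\theta(c)=l\theta(b)$. Since $(l+1)\theta(b)\leq1$, we get $\theta(cb)=\theta(c)+\theta(b)$. Therefore
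\[
\theta(ab)\geq\theta(a^rb)-(r-1)\theta(a)=\theta(a)+\theta(b).
\]
By (A4) the image of $\langle a,b\rangle$ in $G$ is cyclic, so $\langle a,b\rangle$ is cyclic. By the choice of $a$, we conclude that $\gamma\in\langle b\rangle\subset\langle a\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
By Lemma~\ref{lem:odd} we may assume that $G$ contains an involution $t$. Let $c\in\Gamma$ be a lift of $t$. The preimage of the centralizer of $t$ permutes $c$ and $zc$ by conjugation, so it contains the centralizer of $c$ with index at most two. By Lemma~\ref{lem:centralizer} it is finite. Theorem~\ref{thm:shunkov} now shows that $G$ is finite.

To identify $G$ we use the classical count of poles. By Lemma~\ref{lem:centralizer}, each element of $\Gamma\setminus\{1,z\}$ lies in a unique maximal cyclic subgroup, namely its centralizer. Call the short generators of these subgroups \emph{poles}. The group $G$ acts on the poles by conjugation, with non-trivial cyclic stabilizers, and each non-trivial element fixes exactly two poles. If $m_1,m_2,\dots$ are the orders of the stabilizers for the different orbits, then
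\[
2-\frac2{|G|}=\sum_i\Bigl(1-\frac1{m_i}\Bigr).
\]
If there are two orbits, $G$ is cyclic. Otherwise there are three, and $(m_1,m_2,m_3)$ is $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, with $|G|=2m$, $12$, $24$ or $60$. In the first case $G$ has a cyclic subgroup of index two whose complement consists of involutions, so $G$ is dihedral. In the other cases the Sylow subgroup for the largest prime is not normal and there is no element of order $6$. Hence $G$ is $A_4$, $S_4$ or $A_5$.
\end{proof}

\section{The unbounded exponent case}\label{sec:unbounded}

We keep the notation of \S\ref{sec:bounded}. Our aim is to show that this case cannot occur for finitely generated groups.

\begin{theorem}\label{thm:unbounded}
A finitely generated periodic group with an angle structure has bounded exponent.
\end{theorem}

The idea is to build a tangent space to $\Gamma$ at the identity, in the spirit of the solution of Hilbert's fifth problem. In $\SU(2)$, an element of angle $1/2$ acts on the Lie algebra as minus a reflection. Lemma~\ref{lem:reflection} recovers this fact from the axioms, although the tangent space is not known in advance to have finite dimension.

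Suppose then that $G$ is finitely generated and has unbounded exponent. Choose short generators $a_k$ of order $2m_k$, with $m_k\to\infty$, and put $\e_k=m_k^{-1/2}$. All limits and all symbols $o(\cdot)$ in this section are taken along a fixed non-principal ultrafilter on $\N$.

Let $\mathcal V$ be the normal subgroup of $\Gamma^\N$ formed by the sequences $v=(v_k)$ for which $\theta(v_k)/\e_k$ is bounded. Put
\[
|v|=\lim_k\theta(v_k)/\e_k.
\]
By (A2) and (A3), Theorem~\ref{thm:polymath} applies. So $V=\mathcal V/\{v:|v|=0\}$ is an additive subgroup of a Banach space, with the induced norm. The subgroup $\bigcap_{l\geq1}lV$ is a vector space over $\Q$, and its closure $B$ is a real Banach space. Conjugation defines a homomorphism $\Ad$ from $\Gamma^\N$ to the group of linear isometries of $B$. We regard $\Gamma$ as the subgroup of constant sequences.

Let $b_k=a_k^{\lfloor1/\e_k\rfloor}$. The class of $b=(b_k)$ has norm $1$. It lies in $B$, because it is $l$ times the class of $(a_k^{\lfloor1/(l\e_k)\rfloor})$ for every $l\geq1$.

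\begin{lemma}\label{lem:reflection}
Let $s\in\Gamma^\N$ satisfy $\theta(s_k)=1/2+o(\e_k)$. Then $1+\Ad_s$ has rank at most one.
\end{lemma}

\begin{proof}
By (A1) and (A2),
\begin{equation}\label{eq:square}
\theta(zy^2)=|2\theta(y)-1|\qquad\text{for all }y\in\Gamma.
\end{equation}
In particular $|zs^2|=0$, so $\Ad_s^2=1$. For $v\in\mathcal V$ put
\[
L(v)=\lim_k\frac{\theta(v_ks_k)-1/2}{\e_k}.
\]
We have $|L(v)-L(w)|\leq|vw^{-1}|$. So $L$ descends to $V$ and defines a Lipschitz function on $B$.

This function is odd, since
\[
\theta(v_k^{-1}s_k)=\theta(v_ks_k^{-1})=\theta(zv_ks_k)+o(\e_k)=1-\theta(v_ks_k)+o(\e_k).
\]
Next, apply \eqref{eq:square} to $y=v_ks_k$ and use the identity $z(vs)^2=v\cdot svs^{-1}\cdot zs^2$. This gives
\[
2|L(v)|=\|v+\Ad_sv\|\qquad\text{for all }v\in B.
\]
On the fixed space of $\Ad_s$, the function $L$ is therefore continuous, odd, and non-zero away from the origin. If this space had dimension at least two, its unit sphere would be connected and $L$ would vanish somewhere on it. So it has dimension at most one. It contains the image of $1+\Ad_s$.
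\end{proof}

By \eqref{eq:cross}, for each $\gamma\in\Gamma$ there are integers $j_k$ such that
\begin{equation}\label{eq:sk}
s_k=a_k^{j_k}\gamma\quad\text{satisfies}\quad|\theta(s_k)-1/2|\leq1/m_k=\e_k^2.
\end{equation}

\begin{lemma}\label{lem:finiteimage}
The group $\Ad(\Gamma)$ is finite.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the normal subgroup of $\GL(B)$ formed by the operators $T$ such that $T-1$ or $T+1$ has finite rank. By \eqref{eq:sk} and Lemma~\ref{lem:reflection}, the image of $\Gamma$ in $\GL(B)/\mathcal F$ is contained in the image of the abelian group $\prod_k\langle a_k\rangle$. As $\Gamma$ is finitely generated and periodic, its image is finite. So $\Gamma$ has a finite index subgroup $\Gamma_1$ such that $\Ad_\gamma-1$ has finite rank for every $\gamma\in\Gamma_1$.

Let $\gamma_1,\dots,\gamma_r$ generate $\Gamma_1$, and let $E$ be the sum of the images of the operators $\Ad_{\gamma_i}-1$. The space $E$ has finite dimension and is invariant under $\Gamma_1$, and $\Gamma_1$ acts trivially on $B/E$. By Schur's theorem, a finite index subgroup of $\Gamma_1$ acts trivially on $E$ as well. Its elements act on $B$ by operators $T$ of finite order with $(T-1)^2=0$, so they act trivially.
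\end{proof}

\begin{lemma}\label{lem:kernel}
The kernel of $\Ad\colon\Gamma\to\GL(B)$ is abelian.
\end{lemma}

\begin{proof}
Let $\gamma$ be in the kernel. It fixes the class of $b$, so $\theta([\gamma,b_k])=o(\e_k)$. Every element of $\langle a_k\rangle$ can be written as $b_k^lw$, with $l=O(1/\e_k)$ and $\theta(w)\leq\e_k$. The function $y\mapsto\theta([\gamma,y])$ is subadditive and is at most $2\theta(y)$. Hence
\begin{equation}\label{eq:commute}
\max_{y\in\langle a_k\rangle}\theta([\gamma,y])\to0.
\end{equation}

Take $s_k$ as in \eqref{eq:sk}, and put $t_k=a_k^{\lfloor m_k/2\rfloor}$ and $y_k=t_k^{-1}s_k$. By \eqref{eq:square}, both $s_k^2$ and $t_k^2$ tend to $z$. By \eqref{eq:commute}, the commutator of $s_k$ and $t_k$ tends to $1$. So $y_k^2\to1$, and (A2) shows that $y_k$ tends to $1$ or to $z$. Since $y_k\in\langle a_k\rangle\gamma$ and $z\in\langle a_k\rangle$, the distance from $\gamma$ to $\langle a_k\rangle$ tends to zero.

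The same is true for any other element $\gamma'$ of the kernel. The groups $\langle a_k\rangle$ are abelian and the metric is bi-invariant, so $\theta([\gamma,\gamma'])=0$. Thus $\gamma$ and $\gamma'$ commute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
By Lemmas~\ref{lem:finiteimage} and~\ref{lem:kernel}, $\Gamma$ has an abelian subgroup of finite index. Being finitely generated and periodic, $\Gamma$ is finite. This contradicts $m_k\to\infty$.
\end{proof}

\section{The Burnside problem on aspherically ruled manifolds}\label{sec:end}

We can now prove the results of \S\ref{sec:intro}. Theorem~\ref{thm:product} is a special case of Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:main}}

Let $G<\Ham(M)$ be periodic. By Theorems~\ref{thm:angle}, \ref{thm:unbounded} and~\ref{thm:bounded}, each finitely generated subgroup of $G$ is isomorphic to a finite subgroup of $\SO(3)$. So $G$ is locally finite, and we are done if $G$ is finite.

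If $G$ is infinite, it is the directed union of its finite subgroups of order greater than $60$, and these are cyclic or dihedral. The elements of order greater than two then generate a locally cyclic subgroup $A$ of index at most two. Every element outside $A$ is an involution which inverts $A$. A periodic locally cyclic group embeds in $\Q/\Z$. Hence $G$ embeds in $\mathrm O(2)$, which is a subgroup of $\SO(3)$.\qed

\subsection{Proof of Corollary~\ref{cor:symp}}

The flux homomorphism shows that the quotient $\Symp_0(M)/\Ham(M)$ is abelian. A finitely generated periodic group $G<\Symp_0(M)$ therefore has finite image in it. So $G\cap\Ham(M)$ has finite index in $G$ and is finitely generated. It is finite by Theorem~\ref{thm:main}, and so is $G$.\qed

\end{document}
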